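\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\step}[1]{\par\medskip\noindent\emph{Step #1.}\ }
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\wt}{\widetilde}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Disc}{Disc}
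\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{The singular support of a projective morphism is Lagrangian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{singular support} of a morphism $f:X\to S$ of smooth complex varieties is the set of covectors on $S$ whose pullback vanishes at some point of the fiber. This set is isotropic by Sard's theorem. We prove that it is Lagrangian whenever $f$ is projective: all of its irreducible components have dimension $\dim S$.

This does not follow from the involutivity theorem for $D$-modules, since singular fibers can be invisible to cohomology. Our proof counts pseudoholomorphic sections of a fibration over the two-sphere.

As applications, we show that smoothness of a morphism of smooth projective varieties is invariant under deformation, and that so is the existence of a holomorphic one-form without zeros.
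\end{abstract}

\maketitle

\section{Introduction}

\ssec{Overview}

This paper is about the microlocal geometry of algebraic maps. In that subject one records the points over which a map degenerates together with the codirections in which it does so. We begin with the basic definition and some examples, and then state the problem that we solve.

\sssec{}

Let $f:X\to S$ be a projective morphism of smooth complex varieties, with $S$ connected. Its \emph{singular support} is the closed conical subset
$$
\Lambda_f:=\{(s,\xi)\in T^*S \;:\; \xi\circ df_x=0 \text{ for some } x\in f^{-1}(s)\}.
$$
The morphism $f$ is smooth exactly when $\Lambda_f$ lies in the zero section. In general, the nonzero covectors of $\Lambda_f$ project onto the set $\Disc(f)\subseteq S$ of critical values.

If $f$ is a closed embedding, then $\Lambda_f$ is its conormal bundle. If $f$ is a blow-up with smooth center, then $\Lambda_f$ is the union of the zero section and the conormal bundle of the center.

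\sssec{Coherent sheaves}

The pairs $(x,\xi)$ in the definition, for fixed $s$, form the space of singularities of the derived fiber $X_s$. This is the space in which coherent sheaves on $X_s$ have singular support, through the action of Hochschild cochains \cite{AG}. Thus $\Lambda_f$ lists the codirections in which the categories of coherent sheaves on the fibers are singular.

\sssec{$D$-modules}

By Kashiwara's estimate, $\Lambda_f$ contains the characteristic variety of the $D$-module direct image of $\mathcal O_X$. That variety is Lagrangian, by the involutivity theorem \cite{Gabber}. But the inclusion can be strict. Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CKSW} have constructed morphisms from smooth projective varieties to $\PP^1$ that have singular fibers and are nevertheless homology fiber bundles.

\sssec{}

The set $\Lambda_f$ underlies the higher discriminants of Migliorini and Shende \cite{MS}, and it is the set of singular cotangent vectors of Popa and Schnell \cite{PS}. These works show that $\dim\Lambda_f\le\dim S$ and that the components of dimension $\dim S$ are conormal varieties. They leave open whether there can be components of smaller dimension.

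A smaller component would be a singularity of $f$ that is destroyed by a small perturbation. Our goal is to show that there are no such singularities.

\ssec{Involutivity}

Here is the main result.

\begin{thm}\label{thm:main}
Let $f:X\to S$ be a projective morphism of smooth complex varieties, with $S$ connected. Then every irreducible component of $\Lambda_f$ is Lagrangian. Equivalently, $\Lambda_f$ is a finite union of conormal varieties of subvarieties of $S$.
\end{thm}

We do not assume that $f$ is flat or dominant, and we impose no condition on its fibers.

\begin{example}
The theorem is not local on $X$. Consider the non-proper map
$$
\CC^3\longrightarrow\CC^2,\qquad (t,u,z)\longmapsto (t,w)=(t,\,zu^2+tu).
$$
Its critical locus is the line $t=u=0$. Its singular support is the union of the zero section and the single line $\CC\cdot dw\subset T_0^*\CC^2$. The theorem says that this behaviour is impossible for projective morphisms.
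\end{example}

\ssec{Specialization}

Theorem \ref{thm:main} implies that singular support commutes with taking limits.

\begin{thm}\label{thm:limit}
Let $T$ be a smooth connected curve, let $\X$ and $\cS$ be smooth over $T$, and let $f:\X\to\cS$ be a projective $T$-morphism. Then
$$
\Lambda_{f/T}:=\bigcup_{t\in T}\Lambda_{f_t}\subseteq T^*(\cS/T)
$$
is closed, and each of its irreducible components dominates $T$.
\end{thm}

\begin{cor}\label{cor:smooth}
Let $\X$ and $\cS$ be smooth and projective over a connected complex variety $T$, and let $f:\X\to\cS$ be a $T$-morphism. If $f_t$ is smooth for one $t\in T$, then it is smooth for all $t\in T$.
\end{cor}

\begin{cor}\label{cor:forms}
In a smooth projective family over a connected complex variety, if one fiber carries a holomorphic one-form without zeros, then every fiber does. More generally, the maximal number of pointwise linearly independent holomorphic one-forms is the same on all fibers.
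\end{cor}

\sssec{}

Both corollaries were predicted by topological conjectures. For maps to curves, Corollary \ref{cor:smooth} would follow from the conjecture of Fern\'andez de Bobadilla and Koll\'ar \cite{BK} that a homology fiber bundle with smooth total space is smooth.

The first assertion of Corollary \ref{cor:forms} would follow from Kotschick's conjecture \cite{Kot} that a one-form without zeros exists exactly when the manifold fibers over the circle. This holds for surfaces \cite{Sch} and for projective threefolds \cite{HS}; see \cite{Church, DHLW} for more recent work on such forms.

Both conjectures are false in general \cite{CKSW}. We show that these consequences of them are nevertheless true.

\begin{rem}
Corollary \ref{cor:smooth} fails in characteristic $p$. The Verschiebung of a family of elliptic curves is \'etale on ordinary fibers and inseparable on supersingular ones.
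\end{rem}

\ssec{Purity}

We deduce Theorem \ref{thm:main} from a statement about the codimension of the discriminant.

\begin{thm}\label{thm:purity}
Let $g:\Y\to Q$ be a flat projective morphism of smooth complex varieties, and let $b\in\Disc(g)$. Suppose that some line $\ell\subseteq T_bQ$ is transverse to $g$, that is, $\ell+\operatorname{im}(dg_y)=T_bQ$ for all $y\in g^{-1}(b)$. Then $\Disc(g)$ has codimension one at $b$.
\end{thm}

For finite morphisms, and for families of curves \cite{Dol, Ram}, no transversality is needed. In general it cannot be dropped: the singular hyperplane sections of $\PP^1\times\PP^2\subset\PP^5$ form a set of codimension two.

\ssec{Outline of the proof}

\sssec{}

Suppose that Theorem \ref{thm:purity} fails. We take a small holomorphic disc through $b$ in a transverse direction and complete it to a small two-sphere in $Q$. The preimage $M$ of this sphere is a closed symplectic manifold, fibered over $S^2$ with one singular fiber.

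The sphere can be pushed off $b$ and contracted, so $M$ deforms to a product. Consequently the sections of least area, as counted by Gromov--Witten theory, pass through every point of $M$.

\sssec{}

On the other hand, a section cannot pass through a critical point. This is not yet a contradiction, because a stable section could reach a critical point along rational curves in the singular fiber.

To deal with such curves, we resolve the singular fiber. All exceptional components have multiplicity at least two, while a section class has degree one on the whole fiber. We play these two facts against each other using the degeneration formula.

\sssec{}

Several ideas come from earlier work. Counting sections over $S^2$ goes back to Seidel \cite{Seidel} and McDuff \cite{McD}. The comparison between absolute and relative invariants in Section \ref{ssec:compare} adapts the correspondences of Maulik--Pandharipande \cite{MP} and Hu--Li--Ruan \cite{HLR}, and the use of minimal invariants follows \cite{HLR}.

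For isolated singularities, McLean \cite{McL} and Fern\'andez de Bobadilla--Pe\l ka \cite{BP} detect multiplicities by Floer theory. The passage to hypersurface sections in Section \ref{sec:invol} is a form of the Radon transform, as used by Beilinson \cite{Bei}.

\ssec{Conventions}

Varieties are over $\CC$. The fibers of the family in Corollary \ref{cor:forms} are connected. Cohomology has rational coefficients, and curve classes lie in $H_2(-;\ZZ)$ modulo torsion. We do not write the Koszul signs produced by classes of odd degree.

\ssec{Structure of the paper}

Section \ref{sec:GW} states the results of symplectic Gromov--Witten theory that we use. Section \ref{sec:sections} proves that sections of least area cannot sweep out a fibration with a critical point. Section \ref{sec:purity} proves Theorem \ref{thm:purity}. Section \ref{sec:invol} proves Theorem \ref{thm:main} and its consequences.

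\section{Some Gromov--Witten theory}\label{sec:GW}

This section collects the facts that we quote, together with one short lemma. All invariants count connected curves of genus zero. A reference covering the whole section is \cite{HLR}.

\ssec{Absolute and relative invariants}

\sssec{}

Let $N$ be a closed symplectic manifold. For a curve class $A$ and classes $\alpha_i\in H^*(N)$, there are descendant invariants
$$
\la\tau_{k_1}\alpha_1,\dots,\tau_{k_m}\alpha_m\ra^N_A .
$$
We abbreviate a list of insertions by $\varpi$. If $E\subset N$ is a closed symplectic submanifold of real codimension two, there are also relative invariants
$$
\la\varpi\mid(d_1,\gamma_1),\dots,(d_l,\gamma_l)\ra^{N,E}_B .
$$
Here $\gamma_j\in H^*(E)$, and the contact orders $d_j\ge1$ add up to $E\cdot B$. In particular $E\cdot B\ge0$, with equality exactly when $l=0$. We call $\varpi$ the \emph{interior} insertions.

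Both kinds of invariants are unchanged under deformation of the symplectic form. If an invariant in a nonzero class does not vanish, then that class has positive area. In the K\"ahler case it is the class of a holomorphic curve.

\sssec{}\label{sssec:divisor}

Let $\iota:C\hookrightarrow N$ be a closed symplectic submanifold. An insertion is \emph{supported on $C$} if it has the form $\tau_k\iota_*\delta$ with $\delta\in H^*(C)$.

For a symplectic divisor $D$ and $A\neq0$, the divisor equation reads
$$
\la[D],\tau_{k_1}\alpha_1,\dots\ra_A
=(D\cdot A)\la\tau_{k_1}\alpha_1,\dots\ra_A
+\sum_{k_i>0}\la\dots,\tau_{k_i-1}([D]\alpha_i),\dots\ra_A .
$$
Thus, if $D\cdot A\ne0$ and some invariant in class $A$ is nonzero, then some invariant in class $A$ with an insertion supported on $D$ is nonzero.

\ssec{The degeneration formula}

\sssec{}\label{sssec:notation}

Let $C\subset N$ be a connected closed symplectic submanifold of real codimension $2r\geq 2$, with normal bundle $\nu$. Let $p:\wt N\to N$ be the blow-up along $C$, and let $j:E\hookrightarrow\wt N$ be the exceptional divisor. For $r=1$, we have $\wt N=N$ and $E=C$. Recall that
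\begin{equation}\label{eqn:blowup}
H^*(\wt N)=p^*H^*(N)+j_*H^*(E),\qquad \ker(p_*)\subseteq j_*H^*(E).
\end{equation}
A curve class $B$ on $\wt N$ is determined by $p_*B$ and $E\cdot B$.

Let $P=\PP(\nu\oplus\CC)$. It contains $E$ as the divisor at infinity, and $C$ as the zero section $s:C\hookrightarrow P$. The manifold $N$ degenerates to $\wt N\cup_EP$. In our applications $N$ is K\"ahler near $C$, and this is the deformation to the normal cone.

\begin{thm}[\cite{LR, IP}; with descendants, {\cite[\S3]{HLR}}]\label{thm:degen}
Consider an invariant of $N$ in class $A$ with insertions $\varpi,u_1,\dots,u_n$, where $\varpi$ is arbitrary and the $u_i$ are supported on $C$. It equals a finite sum over trees $\Gamma$ with the following decorations:
\begin{itemize}
\item each vertex is assigned to $\wt N$ or to $P$ and carries a curve class there, and the images of these classes in $N$ add up to $A$;
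\item each edge $e$ joins an $\wt N$-vertex to a $P$-vertex and carries a contact order $d_e\ge1$;
\item each insertion is placed at a vertex, and the $u_i$ are placed at $P$-vertices.
\end{itemize}
The term of $\Gamma$ is $\prod_ed_e/|\operatorname{Aut}\Gamma|$ times the product of the relative invariants of $(\wt N,E)$ and $(P,E)$ at the vertices, contracted along each edge with the diagonal class of $E$. A class $\alpha$ from $\varpi$ is replaced by $p^*\alpha$ on $\wt N$, and by the pullback of $\alpha|_C$ on $P$. A class $\iota_*\delta$ from $u_i$ is replaced by $s_*\delta$.
\end{thm}

In a general symplectic sum, the formula computes a sum over all classes with the same image in the singular fiber. Here there is only one such class, because $\wt N\cup_EP$ maps back to $N$.

\ssec{The contribution of the fibers of $P$}

\sssec{}

We need one computation, which is \cite[Theorem 7.1]{HLR}. If $h$ is the hyperplane class, $d\geq 1$ and $0\le i\le r-1$, then
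\begin{equation}\label{eqn:HLR}
\la\tau_{r(d-1)+i}\,\pt\mid(d,h^{r-1-i})\ra_d^{\PP^r,\PP^{r-1}}\neq0 .
\end{equation}

\sssec{}

Write $\psi^k\delta\in H^*(C)[\psi]$ for the insertion $\tau_k\iota_*\delta$ on $N$, and also for $\tau_ks_*\delta$ on $P$. Let
$$
V:=\bigoplus_{d\ge1}H^*(E)
$$
be the space of relative insertions. Let $\lambda$ be the class of a line in a fiber of $P\to C$. For a list $u_J=(\psi^{k_i}\delta_i)_{i\in J}$, define $\Theta(u_J)\in V$ by
$$
\int_E\Theta(u_J)_d\cup\gamma=d\,\la u_J\mid(d,\gamma)\ra_{d\lambda}^{P,E}.
$$
The moduli space here has complex virtual dimension $rd-1+|J|$ relative to $E$. So $\Theta(u_J)_d$ has degree
\begin{equation}\label{eqn:degree}
2(1-rd)+\sum_{i\in J}(\deg\delta_i+2k_i+2r-2).
\end{equation}
In particular it vanishes for large $d$. The list may be empty, and we put $\theta:=\Theta(\emptyset)$.

\begin{lem}\label{lem:Theta}
On lists of length one, $\Theta:H^*(C)[\psi]\to V$ is bijective.
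\end{lem}

\begin{proof}
Curves of class $d\lambda$ lie in fibers of $P\to C$, so this map is $H^*(C)$-linear. The $H^*(C)$-module $V$ is free on the elements
$$
v_k:=(d,h^i),\qquad k=r(d-1)+i,\quad 0\le i\le r-1,
$$
where $h$ is the relative hyperplane class of $E\to C$. For such $k$, formula \eqref{eqn:degree} shows that $\Theta(\psi^k)_{d'}=0$ for $d'>d$, and that $\Theta(\psi^k)_d$ has degree $2i$. Hence $\Theta(\psi^k)$ is a rational multiple of $v_k$ plus an $H^*(C)$-linear combination of $v_0,\dots,v_{k-1}$. Restricting to one fiber, we see that the multiple is $d$ times the number \eqref{eqn:HLR}. So $\Theta$ is triangular with invertible diagonal entries.
\end{proof}

\section{Sections of singular fibrations}\label{sec:sections}

In this section we study Gromov--Witten invariants of section classes, and how they change when we blow up inside a fiber. The outcome is Theorem \ref{thm:least}.

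\ssec{Fibrations and their models}

\sssec{}\label{sssec:fibration}

Fix an area form $\sigma$ on $S^2$ of total area one, and an open disc $\Delta\subset S^2$ with a positively oriented complex coordinate $w$ centered at $0\in\Delta$. By a \emph{fibration} we mean the following data:
\begin{itemize}
\item a closed connected manifold $M$ of real dimension at least four, with a smooth map $\pi:M\to S^2$;
\item a complex structure on $\pi^{-1}(\Delta)$ for which $\pi$ is holomorphic and nowhere locally constant;
\item a closed two-form $\omega$ with rational class, K\"ahler on $\pi^{-1}(\Delta)$, such that $\omega+c\,\pi^*\sigma$ is symplectic for all $c\ge0$.
\end{itemize}

\sssec{}

A \emph{model} is a manifold $N$ obtained from $M$ by finitely many blow-ups along connected compact complex submanifolds of the fiber over $0$. We write $\eta$ and $F$ for the pullbacks to $N$ of $[\omega]$ and $[\sigma]$.

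Let $\K(N)$ be the set of closed two-forms on $N$ that are K\"ahler over $\Delta$ and that equal $c'\omega+c\,\pi^*\sigma$, for some $c'>0$ and $c\ge0$, away from the preimage of a compact subset of $\Delta$. This is a convex set of symplectic forms.

Let $p:\wt N\to N$ be a further blow-up and let $\kappa\in\K(N)$. By the usual construction of K\"ahler forms on a blow-up, $p^*[\kappa]-\varepsilon[E]$ is the class of a form in $\K(\wt N)$ for all small $\varepsilon>0$. In particular, every $\K(N)$ contains forms with rational class. All forms in $\K(N)$ define the same absolute invariants, and the same invariants relative to a smooth complex divisor in the fiber over $0$.

\sssec{}\label{sssec:order}

For curve classes on $N$, write $A'<A$ if $\kappa\cdot A'<\kappa\cdot A$ for all $\kappa\in\K(N)$. Write $A'\le A$ if $A'<A$ or $A'=A$. The set $\K(N)$ is stable under adding positive multiples of the pullbacks of $\omega$ and $\sigma$. Therefore
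$$
A'\le A\quad\Longrightarrow\quad \eta\cdot A'\le\eta\cdot A\ \text{ and }\ F\cdot A'\le F\cdot A .
$$

A \emph{section class} is a class $A$ with $F\cdot A=1$. We say that it is \emph{counted} if some absolute invariant of $N$ in class $A$ is nonzero. It is \emph{counted along $C$} if some such nonzero invariant has an insertion supported on $C$.

Counted classes have positive area. So, if $\kappa\in\K(N)$ has rational class, every nonempty set of counted classes has an element of least $\kappa$-area.

\begin{thm}\label{thm:least}
Let $M$ be a fibration. Suppose that $A_0$ is a section class with $\la\pt\ra_{A_0}^M\ne0$, and that $\eta\cdot A\ge\eta\cdot A_0$ for every counted section class $A$ on $M$. Then $\pi$ has no critical point on $\pi^{-1}(0)$.
\end{thm}

The proof is given in Section \ref{ssec:least}.

\ssec{Absolute versus relative}\label{ssec:compare}

Let $N$ be a model, and let $C$ be a connected compact complex submanifold of the fiber over $0$. We allow $C$ to be a divisor in $N$. We use the notation of Section \ref{sssec:notation}.

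\begin{lem}\label{lem:tree}
Apply Theorem \ref{thm:degen} to a section class $A$, and let $\Gamma$ be a tree with nonzero term. Then exactly one vertex of $\Gamma$, the \emph{root}, carries a section class $B$. It is an $\wt N$-vertex, and:
\begin{enumerate}
\item $p_*B\le A$;
\item $E\cdot B>0$, unless the root is the only vertex;
\item if $p_*B=A$, every other vertex is a $P$-vertex with a single edge, and its class is a multiple of $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B_v$ be the class at an $\wt N$-vertex. It is nonzero, since either the vertex has an edge or $p_*B_v=A$. So $B_v>0$ on $\wt N$. For $\kappa\in\K(N)$ and small $\varepsilon>0$, this gives
\begin{equation}\label{eqn:bound}
\kappa\cdot p_*B_v>\varepsilon\,E\cdot B_v\ge0 .
\end{equation}
Thus $p_*B_v>0$, and $F\cdot B_v\ge0$.

The class at a $P$-vertex is that of a holomorphic curve. Either this curve lies in a fiber of $P\to C$, or the image of its class in $N$ is $>0$. In both cases its $F$-degree is zero.

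The $F$-degrees are thus nonnegative integers with sum one, which gives the root. Assertion (1) follows, and (2) holds because $\Gamma$ is connected. If $p_*B=A$, there is no other $\wt N$-vertex, and the $P$-vertices carry multiples of $\lambda$. Each of them is then joined only to the root, and by a single edge since $\Gamma$ is a tree.
\end{proof}

\sssec{}

Call a relative invariant of $(\wt N,E)$ \emph{admissible} if its interior insertions are pulled back from $N$. For $r=1$, this is no condition. The next proposition goes in the direction opposite to Lemma \ref{lem:tree}.

\begin{prop}\label{prop:inverse}
Suppose that $(\wt N,E)$ has a nonzero admissible invariant in a section class $B$. Then some section class $A\le p_*B$ is counted on $N$. If $E\cdot B>0$, then $A$ can be chosen to be counted along $C$.
\end{prop}

\begin{proof}
We first assume that $E\cdot B>0$.

\step1
Consider the section classes $B'$ with $E\cdot B'>0$ and $p_*B'\le p_*B$ that carry a nonzero admissible invariant. Fix $\kappa\in\K(N)$ with rational class. By \eqref{eqn:bound}, we can choose such a class with $\kappa\cdot p_*B'$ minimal. Let $A$ be its image in $N$.

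Among the nonzero admissible invariants with at least one contact point, in classes with image $A$, choose one with the fewest interior insertions. Write these insertions as $p^*\varpi$. For $l\ge1$, define a multilinear form on $V$ by
$$
\Phi_l\big((d_1,\gamma_1),\dots,(d_l,\gamma_l)\big):=\la p^*\varpi\mid(d_1,\gamma_1),\dots,(d_l,\gamma_l)\ra_{B'}^{\wt N,E}.
$$
Here $B'$ is the unique class with $p_*B'=A$ and $E\cdot B'=\sum d_i$, and the value is zero if there is no such class. Some $\Phi_l$ is nonzero by construction. By \eqref{eqn:bound}, we have $\Phi_l=0$ for large $l$.

\step2
Let $n\ge1$ and $u_1,\dots,u_n\in H^*(C)[\psi]$. Apply Theorem \ref{thm:degen} to $\la\varpi,u_1,\dots,u_n\ra^N_A$, and consider a tree with nonzero term. It has a $P$-vertex, so its root has a contact point.

By the choice of $A$, the class of the root has image $A$. By the choice of $\varpi$, all of $\varpi$ is placed at the root. By Lemma \ref{lem:tree}(3), the tree is a star. Its leaves share the insertions $u_i$ among them, and some leaves may receive none. Put
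$$
\Phi'_l(x_1,\dots,x_l):=\sum_{e\ge0}\frac1{e!}\,\Phi_{l+e}(x_1,\dots,x_l,\theta,\dots,\theta).
$$
The degeneration formula becomes
\begin{equation}\label{eqn:star}
\la\varpi,u_1,\dots,u_n\ra^N_A=\sum_{\{J_1,\dots,J_l\}}\Phi'_l\big(\Theta(u_{J_1}),\dots,\Theta(u_{J_l})\big),
\end{equation}
where the sum runs over the partitions of $\{1,\dots,n\}$ into nonempty subsets.

\step3
Suppose that $A$ is not counted along $C$. Then the left side of \eqref{eqn:star} always vanishes. The only term on the right with $l=n$ is $\Phi'_n(\Theta(u_1),\dots,\Theta(u_n))$. By Lemma \ref{lem:Theta} and induction on $n$, we get $\Phi'_n=0$ for all $n\ge1$. But $\Phi'_l=\Phi_l$ for the largest $l$ with $\Phi_l\ne0$. This contradiction settles the case $E\cdot B>0$.

\step4
Now assume that $E\cdot B=0$, and let $p^*\varpi$ be the interior insertions of the given invariant. If some section class $B'$ with $E\cdot B'>0$ and $p_*B'\le p_*B$ carries a nonzero admissible invariant, we apply the first case to $B'$. Otherwise, by Lemma \ref{lem:tree}, only the tree with one vertex contributes to $\la\varpi\ra^N_{p_*B}$. This invariant then equals the given one, so $p_*B$ is counted.
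\end{proof}

\begin{cor}\label{cor:up}
If $A$ is a counted section class on $\wt N$, there is a counted section class $A'$ on $N$ with $\eta\cdot A'\le\eta\cdot A$.
\end{cor}

\begin{proof}
By \eqref{eqn:blowup}, there is a nonzero invariant in class $A$ each of whose insertions is either pulled back from $N$ or supported on $E$. Apply Theorem \ref{thm:degen} and Lemma \ref{lem:tree} to the divisor $E\subset\wt N$. We obtain a nonzero invariant of $(\wt N,E)$ in a section class $B\le A$, with interior insertions pulled back from $N$. Now apply Proposition \ref{prop:inverse} to $C\subset N$.
\end{proof}

\begin{cor}\label{cor:lower}
Let $D$ be a smooth irreducible component of the fiber of $N$ over $0$, and let $A$ be a section class. Suppose that one of the following holds:
\begin{enumerate}
\item $A$ is counted along $D$ and $D\cdot A\le0$;
\item $A$ is counted and $D\cdot A<0$.
\end{enumerate}
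Then some section class $A'<A$ is counted along $D$.
\end{cor}

\begin{proof}
By Section \ref{sssec:divisor}, (2) implies (1). Assume (1), and apply Theorem \ref{thm:degen} with $C=D$. Every tree has a $P$-vertex. So Lemma \ref{lem:tree} gives a nonzero invariant of $(N,D)$ in a section class $B\le A$ with $D\cdot B>0$. Since $D\cdot A\le0$, we have $B<A$. Proposition \ref{prop:inverse} gives a section class $A'\le B$ counted along $D$.
\end{proof}

\ssec{Sections of least area}\label{ssec:least}

We can now prove the theorem.

\begin{proof}[Proof of Theorem \ref{thm:least}]
Let $Z$ be the set of critical points of $\pi$ on $\pi^{-1}(0)$, and suppose that $Z\neq\emptyset$. Put $a:=\eta\cdot A_0$.

\step1
Blow up a point of $Z$, and then apply embedded resolution \cite{BM} to the fiber over $0$. We obtain a tower of models
$$
N_q\longrightarrow\cdots\longrightarrow N_1\longrightarrow N_0=M,\qquad q\ge1 .
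$$
The centers have codimension at least two and lie over $Z$. The irreducible components $D_i$ of the fiber of $N_q$ over $0$ are smooth. If $\mu_i\ge1$ is the multiplicity of $D_i$, then
\begin{equation}\label{eqn:fiber}
F=\sum_i\mu_i[D_i].
\end{equation}

Let $I$ index the components that are exceptional over $M$. The set $I$ is nonempty, and $\mu_i\ge2$ for $i\in I$. Indeed, $D_i$ maps into $Z$, so the differential of $N_q\to S^2$ vanishes along $D_i$.

Applying the construction of K\"ahler forms at each stage, we find $\kappa\in\K(N_q)$ with
$$
[\kappa]=\eta-\sum_{i\in I}\varepsilon_i[D_i]
$$
for some positive rational numbers $\varepsilon_i$.

By Corollary \ref{cor:up}, every counted section class on every $N_k$ has $\eta$-area at least $a$. Call a section class $A$ \emph{leading} if $\eta\cdot A=a$. If $A$ is leading and $A'\le A$ is a counted section class, then $A'$ is leading too.

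\step2
We claim that $\kappa\cdot A\ge a$ for every counted leading class $A$ on $N_q$.

It suffices to treat such a class of least $\kappa$-area. By Corollary \ref{cor:lower}(2), we have $D_i\cdot A\ge0$ for all $i$. By \eqref{eqn:fiber}, we have $\sum_i\mu_i\,D_i\cdot A=1$. Since $\mu_i\ge2$ for $i\in I$, it follows that $D_i\cdot A=0$ for $i\in I$. Hence $\kappa\cdot A=a$.

\step3
We claim that no leading class on $N_q$ is counted along a component $D_i$ with $i\in I$.

Otherwise, choose such a pair $(A,i)$ with $\kappa\cdot A$ minimal. Corollary \ref{cor:lower}(1) gives $D_i\cdot A>0$. Corollary \ref{cor:lower}(2) gives $D_{i'}\cdot A\ge0$ for every $i'\in I$. Therefore $\kappa\cdot A<\eta\cdot A=a$, which contradicts Step 2.

\step4
Let $H_q\subseteq H^*(N_q)$ be the sum of the Gysin images of $H^*(D_i)$ for $i\in I$. Let $H_k\subseteq H^*(N_k)$ be its pushforward. We show by descending induction on $k$ that an invariant of $N_k$ in a leading class vanishes if one of its insertions is $\tau_m\alpha$ with $\alpha\in H_k$. For $k=q$, this is Step 3.

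Assume the statement for $k+1$. Let $p:N_{k+1}\to N_k$ be the blow-up, with center $C$ and exceptional divisor $E$. Some $D_i$ with $i\in I$ maps birationally onto $E$, so $j_*H^*(E)\subseteq H_{k+1}$. In particular, no leading class on $N_{k+1}$ is counted along $E$.

Apply Proposition \ref{prop:inverse} to the divisor $E\subset N_{k+1}$. It shows that all invariants of $(N_{k+1},E)$ vanish in section classes $B'$ with $\eta\cdot B'\le a$ and $E\cdot B'>0$.

Let $A$ be a leading class on $N_k$, and let $B$ be the class with $p_*B=A$ and $E\cdot B=0$. Apply Theorem \ref{thm:degen} to $C\subset N_k$ in class $A$, and to $E\subset N_{k+1}$ in class $B$. By Lemma \ref{lem:tree} and the vanishing just proved, only the tree with one vertex contributes in either case. Therefore
$$
\la\varpi\ra_A^{N_k}=\la p^*\varpi\mid\ \ra_B^{N_{k+1},E}=\la p^*\varpi\ra_B^{N_{k+1}}.
$$
Finally, suppose that $\alpha=p_*\alpha'$ with $\alpha'\in H_{k+1}$. Then $p^*\alpha-\alpha'\in\ker(p_*)$, so $p^*\alpha\in H_{k+1}$ by \eqref{eqn:blowup}. This completes the induction.

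\step5
Since $I$ is nonempty, the class of a point lies in $H_0$. The class $A_0$ is leading. Step 4 gives $\la\pt\ra^M_{A_0}=0$, contrary to the hypothesis.
\end{proof}

\section{Purity of the discriminant}\label{sec:purity}

In this section we prove Theorem \ref{thm:purity}. We suppose that $\Disc(g)$ has codimension at least two at $b$, and we construct a fibration that violates Theorem \ref{thm:least}. Replacing $\Y$ with $\Y\times\PP^1$, we may assume that the fibers have positive dimension.

\ssec{Reduction to a bidisc}

\sssec{}

Since $g^{-1}(b)$ is compact, transversality to $g$ is an open condition on lines in $T_bQ$. In local coordinates, a general two-plane through $b$ meets $\Disc(g)$ near $b$ only in $b$. So we can find a bidisc $\mathbb D\subset Q$ centered at $b$, with coordinates $(t,w)$, such that $\mathbb D\cap\Disc(g)=\{0\}$ and the $w$-axis is transverse to $g$.

Then $\X:=g^{-1}(\mathbb D)$ is a complex manifold. The function $t$ is a submersion on $\X$, and the map $(t,w)$ is a submersion away from the central fiber. The critical points of $g$ over $b$ are exactly the critical points of $w$ on the manifold $\{t=0\}\subset\X$.

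\sssec{}

By flatness, the central fiber has codimension two in $\X$. Also, $\mathbb D\smallsetminus\{0\}$ is simply connected. It follows that each connected component of $\X$ has connected fibers over $\mathbb D\smallsetminus\{0\}$. We replace $\X$ with a component that contains a critical point.

After shrinking $\mathbb D$, we may embed $\X$ in $\PP^m\times\mathbb D$. This gives a K\"ahler form $\Omega$ on $\X$ with rational class.

\ssec{A family of spheres}

\sssec{}

Consider the part of $\mathbb D$ where $t$ is real and nonnegative. It has real dimension three. Choose in it a compact convex body with smooth boundary that meets $\{t=0\}$ in a closed disc centered at the origin. Let $S^2$ be the boundary of this body, and let $\Delta\subset S^2$ be the interior of the disc. Orient $S^2$ by the coordinate $w$ on $\Delta$, and choose an area form $\sigma$ of total area one.

By translating and then contracting, we obtain a smooth family of maps $\gamma_s:S^2\to\mathbb D$, for $s\in[0,1]$, such that:
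\begin{itemize}
\item $\gamma_s$ is the inclusion translated by $(s,0)$, for all small $s\geq 0$;
\item the image of $\gamma_s$ avoids the origin for $s>0$;
\item $\gamma_1$ is constant.
\end{itemize}

\sssec{}

Each $\gamma_s$ is transverse to $\X\to\mathbb D$. Hence the fiber products
$$
M_s:=\X\times_{\mathbb D,\gamma_s}S^2\subset\X\times S^2
$$
form a smooth family of closed manifolds, with projections $\pi_s:M_s\to S^2$. The last one is $M_1=Y\times S^2$, where $Y$ is a smooth fiber.

\begin{lem}\label{lem:Thurston}
There is an integer $K>0$ such that $\Omega+c\,\sigma$ restricts to a symplectic form on $M_s$ for all $s\in[0,1]$ and all $c\ge K$.
\end{lem}

\begin{proof}
For small $s$, the manifold $\pi_s^{-1}(\Delta)$ is an open subset of the complex submanifold $\{t=s\}\subset\X$, and $\pi_s$ is holomorphic on it. There the form is K\"ahler for all $c\ge0$.

These sets form an open neighborhood of $\pi_0^{-1}(0)$ in $\bigcup_sM_s$. On its compact complement, $\pi_s$ is a submersion and $\Omega$ is nondegenerate on the fibers. We now argue as in \cite{Thurston}. If $M_s$ has real dimension $2n$, then
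$$
(\Omega+c\,\sigma)^n=\Omega^n+nc\,\Omega^{n-1}\wedge\sigma ,
$$
and $\Omega^{n-1}\wedge\sigma$ has no zeros on that compact set. So the left side has no zeros there for large $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:purity}]
With $\omega=\Omega+K\sigma$, the manifold $M_0$ is a fibration in the sense of Section \ref{sssec:fibration}. It has a critical point over $0$.

By Lemma \ref{lem:Thurston}, it is deformation equivalent to the K\"ahler product $Y\times\PP^1$. The classes $[\Omega]$ and $[\sigma]$ come from $\X\times S^2$, so they are constant along the deformation.

On the product, a counted section class has the form $\beta+[\PP^1]$, where $\beta$ is zero or the class of an effective curve in $Y$. Its area is $\Omega\cdot\beta+K\ge K$. The class $A_0=[\PP^1]$ has area $K$. The curves in this class are the unobstructed curves $\{y\}\times\PP^1$, so $\la\pt\ra_{A_0}=1$.

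By deformation invariance, $M_0$ satisfies the hypotheses of Theorem \ref{thm:least}. Hence it has no critical point over $0$, a contradiction.
\end{proof}

\section{Involutivity and its consequences}\label{sec:invol}

We first deduce Theorem \ref{thm:main} by applying Theorem \ref{thm:purity} to a family of hypersurface sections. We then turn to families of morphisms.

\ssec{Hypersurface sections}

The following lemma is well known; see \cite{MS, PS}.

\begin{lem}\label{lem:isotropic}
Every irreducible component of $\Lambda_f$ is isotropic. In particular, $\dim\Lambda_f\le\dim S$.
\end{lem}

\begin{proof}
The set $\Lambda_f$ is the image of the variety of pairs $(x,\xi)\in X\times_ST^*S$ with $\xi\circ df_x=0$. The tautological one-form of $T^*S$ pulls back to zero on the smooth locus of this variety. By generic smoothness, it vanishes on a dense open subset of each component of $\Lambda_f$.
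\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $n=\dim S$. By Lemma \ref{lem:isotropic}, we must exclude components of dimension less than $n$. The second formulation then follows, because an irreducible closed conical Lagrangian is the conormal variety of its image in $S$.

\step1
We may assume that $X$ is connected. The statement is local on $S$. After shrinking $S$, compactifying, and resolving singularities at the boundary, we may assume that $X$ and $S$ are projective.

Suppose that $\Lambda_0$ is a component of dimension less than $n$. It does not lie in the zero section. Indeed, if $f$ is dominant, then $\Lambda_f$ contains the whole zero section. If $f$ is not dominant, then $\Lambda_f$ contains a line over each point of $f(X)$.

Choose $(s,\xi)\in\Lambda_0$, with $\xi\neq0$, lying on no other component of $\Lambda_f$.

\step2
Let $L$ be the third power of a very ample line bundle on $S$. Its sections take arbitrary one-jets at any two distinct points. Put $Q:=H^0(S,L)$, and consider
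$$
\Y:=\{(x,\varphi)\in X\times Q:\varphi(f(x))=0\},\qquad g:\Y\to Q .
$$
The variety $\Y$ is a vector bundle over $X$, so it is smooth, and $g$ is projective.

The set $\Disc(g)$ is the image of the closed set
$$
R:=\{(s',\varphi)\in S\times Q\;:\;\varphi(s')=0,\ (s',d\varphi(s'))\in\Lambda_f\}.
$$
The last condition does not depend on a trivialization of $L$, since $\Lambda_f$ is conical. Locally on $S$, the set $R$ is an affine bundle over $\Lambda_f$ of rank $\dim Q-n-1$. Let $R_0$ be its component over $\Lambda_0$. Then $\dim R_0\le\dim Q-2$.

\step3
Trivialize $L$ near $s$. Let $Q_0\subset Q$ be the affine subspace defined by $\varphi(s)=0$ and $d\varphi(s)=\xi$. Its elements take arbitrary one-jets at any $s'\ne s$. So the pairs $(s',\varphi)\in R$ with $s'\ne s$ and $\varphi\in Q_0$ form a set of dimension at most
$$
\dim\Lambda_f+\dim Q_0-n-1<\dim Q_0 .
$$
Hence, for general $b\in Q_0$, the only point of $R$ over $b$ is $(s,b)$. This point lies on no component of $R$ other than $R_0$. Since $R\to Q$ is proper, $\Disc(g)$ coincides near $b$ with the image of $R_0$. It therefore has codimension at least two at $b$.

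\step4
The section $b$ does not vanish identically on $f(X)$. Otherwise $(s',b)\in R$ for every $s'\in f(X)$, so $f(X)=\{s\}$ and $\Lambda_f=T_s^*S$, which has dimension $n$. Thus the fibers of $g$ near $b$ are divisors in $X$, and $g$ is flat there.

All critical points of $g$ over $b$ lie in $f^{-1}(s)\times\{b\}$. So any $\varphi\in Q=T_bQ$ with $\varphi(s)\ne0$ spans a line transverse to $g$. By Theorem \ref{thm:purity}, $\Disc(g)$ has codimension one at $b$. This contradicts Step 3.
\end{proof}

\ssec{Families of morphisms}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
We may assume that $\cS$ is connected, of relative dimension $n$ over $T$. Let $\rho:T^*\cS\to T^*(\cS/T)$ be the projection. Its kernel is spanned by $dt$, for a local coordinate $t$ on $T$.

Since $\X\to T$ is smooth, the pullback of $dt$ to $\X$ has no zeros. So the closed cone $\Lambda_f$ meets $\ker\rho$ only in the zero section. It follows that $\rho$ is finite on $\Lambda_f$.

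A covector on $\X$ vanishes on the tangent space of the fiber exactly when it is a multiple of $dt$. Therefore $\rho(\Lambda_f)=\Lambda_{f/T}$, and this set is closed.

By Theorem \ref{thm:main}, all components of $\Lambda_{f/T}$ have dimension $n+1$. By Lemma \ref{lem:isotropic}, its fibers over $T$ have dimension at most $n$. So every component dominates $T$.
\end{proof}

\sssec{}

Any two points of a connected variety are joined by a chain of images of smooth connected curves. For both corollaries, we may therefore assume that the base $T$ is a smooth connected curve.

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Since $\X\to T$ is proper, $f_t$ is smooth for $t$ in a dense open subset of $T$. Over this subset, $\Lambda_{f/T}$ lies in the zero section. By Theorem \ref{thm:limit}, all of $\Lambda_{f/T}$ lies in the zero section. So every $f_t$ is smooth.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:forms}]
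After a finite surjective base change by a smooth connected curve, the family $\X\to T$ has a section. Let $f:\X\to\mathcal A$ be the resulting morphism to the relative Albanese variety.

Let $\mathcal V\to T$ be the vector bundle with fibers $H^0(\X_t,\Omega^1)=H^0(\mathcal A_t,\Omega^1)$. Then $T^*(\mathcal A/T)=\mathcal A\times_T\mathcal V$. The image of $\Lambda_{f/T}$ in $\mathcal V$ is the closed cone $\mathcal W$ of one-forms that have a zero.

By Theorem \ref{thm:limit}, every component of $\mathcal W$ dominates $T$. Being a closed cone, it contains the zero section, and so it surjects onto $T$. Since $T$ is a smooth curve, all of its fibers have the same dimension. Hence $\codim(\mathcal W_t\subseteq\mathcal V_t)$ does not depend on $t$.

This codimension is the largest dimension of a linear subspace of $\mathcal V_t$ that meets $\mathcal W_t$ only at the origin. Equivalently, it is the maximal number of pointwise linearly independent holomorphic one-forms on $\X_t$.
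\end{proof}

\end{document}
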